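\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bh}{{\mathbf h}}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\rank}{rank}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp Dispersion for Schr\"odinger Operators with Typical Periodic Potentials on $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
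\maketitle

\begin{abstract}
\noindent For almost every sufficiently smooth periodic potential on $\R^d$, the Schr\"odinger evolution, smoothed by a fixed power of the Hamiltonian, decays from $L^1$ to $L^\infty$ like $t^{-3/4}$, $t^{-7/6}$, $t^{-13/8}$, $t^{-25/12}$ when $d=2,3,4,5$. These exponents cannot be improved. In high dimensions the exponent is $d/2-O(\sqrt d)$, and a loss of order $\sqrt d$ is necessary. All energies are included and nothing is assumed about band crossings.
\end{abstract}

\section{Introduction}

Consider the Schr\"odinger equation
\begin{equation}
\frac1i\partial_t\psi=H\psi,\qquad H=-\Delta+V(x),\qquad x\in\R^d .
\end{equation}
When $V=0$, the norm of $e^{itH}:L^1\to L^\infty$ is a multiple of $|t|^{-d/2}$. This rate survives on the continuous subspace for many decaying potentials (\cite{JSS}). A periodic potential changes the dispersion relation, and the rate changes with it.

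The case $d=1$ is understood. Cai \cite{Ca} studied the one-gap Lam\'e potentials, obtained the rate $t^{-1/3}$ for almost all periods, and showed that it is optimal. The same upper bound holds for all finite-gap potentials (Firsova \cite{Fi}) and for all smooth periodic potentials (Cuccagna \cite{Cu}). Discrete periodic and limit-periodic operators are treated in \cite{DFY} and \cite{BDFY}. These results depend on one-dimensional Floquet theory.

For $d\ge2$, a sum of one-dimensional potentials gives $t^{-d/3}$. Sharp rates are also known for some lattice equations with an explicit dispersion relation (\cite{Sc}, \cite{BG}, \cite{BCH}). For a general periodic potential the band functions are not explicit, they are singular where they cross, and there are infinitely many of them. The genericity theorems of \cite{CV}, \cite{KR} and, most recently, Tao and Yang \cite{TY} concern critical points or edges of bands. A dispersive estimate requires control of higher derivatives at every point of every band, with constants that can be summed over the energy. We obtain this control for almost every potential.

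Let $\Lambda\subset\R^d$ be a lattice, $\Lambda^*$ its dual, and $\T=\R^d/\Lambda$ with normalized measure. Put $e_m=e^{im\cdot x}$ and $\la m\ra=1+|m|$. Let $X_r$ be the space of real functions on $\T$ with $\|V\|_r=\sum\la m\ra^r|\hat V(m)|<\infty$. ``Almost every'' refers to
\begin{equation}\label{eq:V}
V=V_0+G,\qquad G=\sum_{m\in\Lambda^*}\la m\ra^{-r-d-1}g_me_m .
\end{equation}
Here $V_0\in X_r$ is arbitrary, and the $g_m$ are standard Gaussians, complex for $m\ne0$, and independent except that $g_{-m}=\overline{g_m}$. Let $q$ be the largest integer with $q(q+1)/2\le d$, and set
$$\sigma_2=\frac34,\quad\sigma_3=\frac76,\quad\sigma_4=\frac{13}8,\quad\sigma_5=\frac{25}{12},\qquad\sigma_d=\frac d2-\frac q2\quad(d\ge6).$$

\begin{theorem}\label{thm:main}
Let $d\ge2$. For every integer $r\ge r_0(d)$ there is $\nu=\nu(d,r)$ with the following property. For every lattice $\Lambda$ and every $V_0\in X_r$, almost every potential \eqref{eq:V} satisfies
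\begin{equation}\label{eq:main}
\|e^{itH}(1+H^2)^{-\nu}\psi_0\|_{L^\infty(\R^d)}\le C_V(1+|t|)^{-\sigma_d}\|\psi_0\|_{L^1(\R^d)},\qquad t\in\R .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:opt}
Put $\sigma_d^*=\sigma_d$ for $d\le5$ and $\sigma_d^*=d/2-q/6$ for $d\ge6$. For every $\Lambda$ there is a nonempty open set of $V\in X_r$ such that, for every $\nu$,
$$\|e^{itH}(1+H^2)^{-\nu}\|_{L^1\to L^\infty}\ge c_{V,\nu}\,t^{-\sigma_d^*},\qquad t>1,$$
with $c_{V,\nu}>0$. This set has positive probability for every $V_0$.
\end{theorem}

Thus the typical rate is better than $t^{-d/3}$ in low dimensions, and it is integrable in time for all $d\ge3$. Global Strichartz estimates and a version for generic $C^\infty$ potentials are given in Corollary~\ref{cor}. We do not optimize $\nu$. Our value is large compared with $r$, so the smoothness of the data has to be measured by powers of $H$ rather than of $\Delta$. For $d\ge6$ we determine the order of the loss $d/2-\sigma_d$ but not its exact value.

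Two ideas drive the proof. First, we vary the potential to second order. Every nontrivial linear combination of Taylor coefficients of the bands that is allowed by time reversal has a Hessian in $V$ of large rank, with bounds polynomial in the energy (Section 3). It follows that almost surely the bands stay polynomially far from all non-generic singularities (Section 4). Second, we write the contribution of several crossing bands as one scalar oscillatory integral over quasimomentum and a projective space. Its phase is analytic and has only the singularities of generic caustics (Sections 2 and 5). The standard results that we use are stated in the appendix as (A)--(E).

\section{Preliminaries}

Throughout, $r\ge r_0(d)$ is large and $\|V\|_r\le b$. Implicit constants may depend on $d,r,b,\Lambda$. Exponents, usually written $C$ or $a$, depend only on $d$ and $r$. We write $\cH$ for the real Sobolev space $H^{r+d+1}(\T)$, normed so that $G$ is its standard Gaussian, and $s_p$ for the $p$-th largest singular value.

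Let $D=-i\nabla$ and $H(k)=|D+k|^2+V$ on $L^2(\T)$, with $k$ in a fixed large ball. There are $O(\lambda^d)$ eigenvalues below $\lambda\ge2$, and they are Lipschitz in $k$ with constant $O(\lambda)$. For $f\in C_c^\infty(\R)$ the kernel of $e^{itH}f(H)$ is
\begin{equation}\label{eq:K}
K(t,x,x')=\int\chi_0(k)e^{ik\cdot(x-x')}\big[e^{itH(k)}f(H(k))\big](x,x')\,dk,
\end{equation}
where $\chi_0\in C_c^\infty$ has integral one and $\sum_m\chi_0(k+m)$ is constant.

Put $N_0=6(d+2)$ and let $0<\gamma\le1/2$. A \emph{$(\lambda,\gamma)$-cluster} at $k_0$ is a group of $N\le N_0$ consecutive eigenvalues $E_1\le\dots\le E_N\le\lambda$ of $H(k_0)$, of diameter at most $1-\gamma$ and at distance at least $\gamma$ from the other eigenvalues. We write $L=\lambda/\gamma$ and call a quantity \emph{moderate} if it is $O(L^C)$.

Let $P_W(k)$ be the corresponding Riesz projection of $H(k)+W$, let $P=P_0$, and let $u_0$ be a row of $N$ orthonormal functions spanning the range of $P(k_0)$. Define
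\begin{gather*}
u(k)=Pu_0(u_0^*Pu_0)^{-1/2},\qquad u_W(k)=P_Wu(u^*P_Wu)^{-1/2},\\
M_W(k)=u_W^*(H(k)+W)u_W,\qquad M=M_0 .
\end{gather*}
Then $H(k)u=uM$. By the Neumann series on a contour at distance $\gamma/2$ from $[E_1,E_N]$, these objects extend holomorphically to $|k-k_0|+\|W\|_\infty\le cL^{-C}$ with moderate bounds. Adjoints are always continued analytically from real arguments. By elliptic regularity $u(k)\in H^{r+2}(\T)$, with moderate norm.

Let $J$ be the space of $7$-jets at $h=k-k_0=0$ of Hermitian $N\times N$ matrix functions. If $k_0\in\frac12\Lambda^*$, the conjugation $f\mapsto e_{-2k_0}\bar f$ intertwines $H(k_0+h)$ and $H(k_0-h)$, and we choose $u_0$ fixed by it. The jet of $M_W$ then lies in
$$J^s=\{B\in J:B(-h)=\overline{B(h)}\}.$$
We put $J(k_0)=J^s$ in this case and $J(k_0)=J$ otherwise.

Call a real function germ \emph{tame} if it is noncritical, or if it is critical and
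\begin{itemize}
\item its Milnor number is at most $d+1$, when $d\le5$;
\item its Hessian has corank at most $q$, when $d\ge6$.
\end{itemize}
The number of variables is arbitrary. By (A), tameness depends only on the $7$-jet. For $B\in J$, $v\in\R^d$ and $U\in U(N)$ consider the phase
\begin{equation}\label{eq:phase}
\Phi(h,z)=\la\omega,B(h)\omega\ra-v\cdot h,\qquad\omega=\frac{U(1,z)}{\sqrt{1+|z|^2}},\quad z\in\C^{N-1}=\R^{2N-2}.
\end{equation}
Let $Z\subset J$ be the set of $B$ for which some such phase is not tame at $0$. It is a closed semialgebraic cone. It is invariant under dilations of $h$ and under conjugation by analytic unitary matrices $U(h)$, which only change coordinates in $(h,[\omega])$. Hence a moderate change of frame alters $\dist(M,Z)$, the distance from the jet of $M$ to $Z$, by a moderate factor.

We need two algebraic lemmas.

\begin{lemma}\label{lem:codim}
$Z$ has codimension at least $d+1$ in $J$, and $Z\cap J^s$ has codimension at least $1$ in $J^s$.
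\end{lemma}

\begin{proof}
The phase is critical at $(0,[\omega])$ only if $\omega$ is an eigenvector of $B(0)$, and $v$ is then determined. This imposes $2N-2$ conditions on $B$, while $[\omega]$ has $2N-2$ parameters. So we fix $\omega$ and count the further conditions.

Suppose the eigenvalue has multiplicity $n+1$, which costs $n^2$ conditions. The Hessian in $z$ has kernel $\C^n$, and the mixed derivatives in $h$ and this kernel form a real linear map $l:\R^d\to\C^n$. If $l$ has rank $2n-e$, the total number of conditions is
$$n^2+e(d-2n+e)=(n-e)^2+ed .$$
For $e\ge1$ this is at least $d+1$ unless $n=e=1$. In that case $B(0)$ has a double eigenvalue, and the derivative of the traceless part of the corresponding $2\times2$ block is a map $\R^d\to\R^3$ of rank at most $2$. Such $B$ have codimension $3+(d-2)$ in $J$, whatever $\omega$ is.

If $e=0$, choose linear coordinates $h=(h',h'')$, depending only on the $1$-jet of $B$, such that $l$ is bijective on the $h''$-space. The Hessian of $\Phi$ in $(h'',z)$ is then nondegenerate. By the splitting lemma, $\Phi$ is tame exactly when its critical value $\Psi(h')$ in these variables is tame. Adding to $B$ a scalar polynomial $p(h')=O(|h'|^2)$ adds $p$ to $\Psi$. By (A), the $p$ for which $\Psi+p$ is not tame have codimension at least $d+1$. This proves the first claim.

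In $J^s$, the jets with simple eigenvalues at $0$, each having a nondegenerate Hessian, are dense: add a real symmetric constant and a multiple of $|h|^2$. They are not in $Z$. So the semialgebraic set $Z\cap J^s$ has empty interior.
\end{proof}

\begin{lemma}\label{lem:sphere}
If $p$ is a complex homogeneous polynomial of degree $n$ on $\R^d$ and $\xi,\xi'$ are unit vectors, then
$$\int_{S^{d-1}}|p(\xi-\omega)+p(\xi'-\omega)|^2d\omega\ge c_{n,d}\|p\|^2 .$$
\end{lemma}

\begin{proof}
By compactness it suffices to show that $p=0$ if the integrand vanishes identically. This is clear if $n=0$ or $\xi=\xi'$. Otherwise cut the sphere by any affine $2$-plane through $\xi,\xi'$. On the resulting circle, $p(\xi-\omega)$ is a trigonometric polynomial of degree at most $n$ which vanishes to order $n$ at both $\xi$ and $\xi'$. So it equals $Cl(\xi-\omega)^n$, where $l\neq0$ is a linear form on the directions of the plane with $l(\xi-\xi')=0$. By homogeneity $p=Cl^n$ on these directions. Since $l(\xi-\omega)=l(\xi'-\omega)$, we get $C=0$. Every vector is a direction of some such plane.
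\end{proof}

\section{Analysis of the second variation}

\begin{lemma}\label{lem:hess}
Fix $p\ge1$. There is $Y(\lambda,\gamma)<\infty$ with the following property. Let $\|V\|_r\le b$, and let $k_0\in\frac12\Lambda^*$ or $\dist(k_0,\frac12\Lambda^*)\ge\gamma$. For every $(\lambda,\gamma)$-cluster at $k_0$ and every unit linear functional $c$ on $J(k_0)$, the Hessian of $W\mapsto c(M_W)$ at $W=0$, as an operator on $\cH$, has
$$s_p\ge1/Y(\lambda,\gamma).$$
Moreover, there is a constant $\lambda_0$, independent of $\gamma$, such that $Y$ can be taken moderate for clusters with $E_1\ge\lambda_0$.
\end{lemma}

The proof takes five steps.

\medskip
\textbf{Step 1.} We compute the Hessian. Let $R(k,z)=(H(k)-z)^{-1}(1-P(k))$, which is holomorphic for $z$ near $[E_1,E_N]$. The linear term $X$ of $u_W-u$ is determined by
$$H(k)X-XM=-(1-P)Wu,\qquad u^*X=0 .$$
The quadratic term has component $-\frac12uX^*X$ along $u$. Substitution gives
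\begin{equation}\label{eq:second}
M_W=M+u^*Wu+\tfrac12(u^*WX+X^*Wu)+O(\|W\|_\infty^3).
\end{equation}
If $J(k_0)=J^s$, extend $c$ to $J$ so that it is invariant under $B(h)\mapsto\overline{B(-h)}$. In all cases extend it complex linearly to all matrix jets. For a scalar holomorphic $f(k,z)$ define kernels on $\T\times\T$ by
\begin{align*}
\cA_+^x(f)&=c\big[f(k,M(k))\,u(k,x)^*u(k,y)\big],\\
\cA_+^y(f)&=c\big[u(k,x)^*u(k,y)\,f(k,M(k))\big].
\end{align*}
We drop the superscript when $f$ does not depend on $z$. The ranks of these kernels are bounded in terms of $d$. They vanish when $f=O(|k-k_0|^8)$, and also when $f$ is a multiple of
$$\pi(z)=\prod_{i=1}^N(z-E_i)^{n_1},\qquad n_1=15d+1,$$
because $\pi(M(k))=O(|k-k_0|^{n_1})$.

For an operator $g$ and a finite rank kernel $A$, let $g\circ A$ be the operator with kernel $g(x,y)A(x,y)$. Thus $g\circ(a\otimes a')=a\,g\,a'$. For operator-valued $f$, let $\cA_+^x[f]$ and $\cA^y_+[f]$ be the operators obtained by inserting the kernel of $f$ in the formulas above. Each is a sum of boundedly many terms $g\circ A$, where $g$ is a derivative of $f$ of bounded order at some $(k_0,E_i)$. By \eqref{eq:second}, the quadratic term of $c(M_W)$ is $-\frac12\la W,Q_+W\ra$, where $Q_+=\cA_+^x[R]+\cA_+^y[R]$. The two summands are adjoint to each other. On real $W$ the Hessian is therefore the form of $-Q/2$, where
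$$Q=Q_++\overline{Q_+}.$$

Let $k_*$ be a point of $\frac12\Lambda^*$ nearest to $k_0$. Put $\kappa=k_0-k_*$ and $k_\pm=k_*\pm\kappa$. The operator $\overline{Q_+}$ has the same form as $Q_+$, for the conjugate cluster at $k_-$ with frame $e_{-2k_*}\overline{u(2k_*-k)}$. We denote its functionals by $\cA_-^x,\cA_-^y$. If $\kappa=0$, they coincide with $\cA_+^x,\cA_+^y$.

For any matrix polynomial $B$, orthonormality of $u$ gives
$$c(B)=\iint c\big[u(k,x)^*u(k,y)\,f_{x,y}(k)\big]dx\,dy,\qquad f_{x,y}(k)=u(k,x)B(k)u(k,y)^* .$$
Expanding $f_{x,y}$ at $k_0$, we conclude that
\begin{equation}\label{eq:nonzero}
\max_{|\beta|\le7}\|\cA_+((k-k_0)^\beta)\|_{L^2(\T\times\T)}\gtrsim L^{-C}.
\end{equation}

\medskip
\textbf{Step 2.} We show that $Q$ has infinite rank. Put $\psi=e^{ik\cdot x}u$ and
$$\Gamma(x,y)=2\,\mathrm{Re}\;c\big[\psi(k,x)^*\psi(k,y)\big],\qquad x,y\in\R^d .$$
This kernel is real and symmetric. It is nonzero by \eqref{eq:nonzero}. Indeed, $\Gamma(x,y+l)$ is an exponential polynomial in $l\in\Lambda$, and its two characters $e^{\pm ik_0\cdot l}$ differ unless $\kappa=0$, when the two terms are equal.

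We have $\Gamma\in\mathcal S\otimes\mathcal S$, where $\mathcal S$ is spanned by the entries of $\partial_k^\alpha\psi(k_0,\cdot)$, $|\alpha|\le7$, and their conjugates. Its dimension is at most some $n_2(d)$, and $\pi(H)\mathcal S=0$. By unique continuation, applied to one factor of $\pi$ at a time, no nonzero element of $\mathcal S$ vanishes on an open set.

Let $\mathcal S_j(x)$ consist of the elements whose $j$-jet at $x$ is zero. On a ball where these spaces have constant dimensions for $j\le n_2+1$, we have $\mathcal S_j=\mathcal S_{j+1}$ for some $j\le n_2$. Differentiation shows that the derivatives of a section of $\mathcal S_j(x)$ are again sections. So $\mathcal S_j(x)$ is constant on the ball, and hence zero. Thus $\Gamma$ has a nonzero derivative of order at most $2n_2$ somewhere on the diagonal. Let $j$ now be the least such order. On the diagonal $\partial_x$ acts as $-\partial_y$ in derivatives of order $j$. Therefore some $\partial_y^\beta\Gamma$ with $|\beta|=j$ is not identically zero there, and $j$ is even by symmetry.

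For a periodic differential operator $T$ we have
$$H(e_mT\psi)-e_mT\psi M=e_m(|m|^2T+\mathcal LT)\psi,\qquad\mathcal LT=2m\cdot D\,T+[H,T].$$
Given $a\in C^\infty(\T)$, take $T=\sum_{n\le j+2}(-1)^n|m|^{-2n-2}\mathcal L^n(a)$. The right side is then $e_ma\psi+O(|m|^{-j-3})$. Since $r$ is large, $P(k)$ applied to $e_mau$ or to $e_me^{-ik\cdot x}T\psi$ is $O(|m|^{-j-3})$. So $-e_me^{-ik\cdot x}T\psi$ is the function $X$ belonging to $W=e_ma$, up to an error of that size in $L^2$, uniformly for complex $k$ near $k_0$. The operator $\mathcal L^n(a)$ has order at most $n$ and equals $(2m\cdot D)^na$ up to coefficients $O(|m|^{n-1})$. Hence
$$\sum_\pm\cA_\pm^y[R](e_ma)=e_m\,a\,|m|^{-2j-2}\,(2m\cdot D_y)^j\Gamma\big|_{y=x}+O(|m|^{-j-3}).$$
Choose $m_0\neq0$ and a real $a$ with $\int a^2(m_0\cdot D_y)^j\Gamma|_{y=x}\ne0$. This number is real. Consider the matrix of $Q$ on the functions $ae_{nlm_0}$, $1\le n\le p$. Multiplied by $l^{j+2}$, it tends to an invertible diagonal matrix as $l\to\infty$. So $Q$ has infinite rank.

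For fixed $\lambda,\gamma,b$, the data $(V,k_0,u_0,c)$ range over a compact set, with the uniform topology on $V$, and the Hessian depends continuously on them. This proves the first assertion of the lemma.

\medskip
\textbf{Step 3.} Now let $E=E_1=\rho^2$ be large. Until the last paragraph of Step 5, all ranks, numbers of terms and exponents depend only on $d$. We choose a small $\theta$, then a much smaller $\epsilon_0$, and then $r_0$. There are two cases.
\begin{itemize}
\item If $|\kappa|\le\rho^{-\theta/4}$, put $\ell=\rho^{\theta^2}$, $\cA=\cA_++\cA_-$, $k_1=k_*$, $\kappa'=\kappa$.
\item Otherwise put $\ell=\rho^\theta$, $\cA=\cA_+$, $k_1=k_+$, $\kappa'=0$. In this case Steps 3 and 4 are also applied separately to $\cA_-$, with center $k_-$.
\end{itemize}
With $\epsilon=\rho^{-1}+|\kappa'|$, each of the finitely many products $\ell^C\epsilon^a$ ($a>0$) that occur below is $O(1)$, provided $\theta$ is small.

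Write $k=k_1+h$ and $I=\{0,\dots,15\}^d$. Put $A_\beta=\cA(h^\beta)$ and $\bA=(A_\beta)_{\beta\in I}$. The functional $\cA$ kills the multiples of $(h_i^2-\kappa_i'^2)^8$. Reduction modulo these polynomials gives bounded commuting matrices $\bh_i$, with eigenvalues $\pm\kappa_i'$, such that $(\bh_i\bA)_\beta=\cA(h_ih^\beta)$. We have $\bh_i=\bn_i+O(\epsilon)$, where $\bn_i$ is the shift of the $i$-th index. Any product of $n_1$ of the $\bn_i$ vanishes.

By \eqref{eq:nonzero}, $\|\bA\|\gtrsim L^{-C}$. In the first case, if $\kappa\ne0$, we use here a polynomial with coefficients $O(\gamma^{-C})$ whose $7$-jets at $k_+$ and $k_-$ are $1$ and $0$. We rescale $c$ so that $\|\bA\|=1$, and we shall prove
\begin{equation}\label{eq:goal}
s_p(Q)\gtrsim\rho^{-1}\quad\text{on }L^2(\T).
\end{equation}

Let $\xi$ be either $\xi_y=D_y+k_1$ or $\xi_x=-D_x+k_1$, and let $V$ act in the same variable. Put
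$$\bH=(\xi+\bh)\cdot(\xi+\bh)+V-E,\qquad\Theta=\Theta(\xi)=(|\xi|^2-E)/\rho,\qquad\hat\xi=\xi/|\xi|,$$
with $\hat 0$ any unit vector. The identity $H(k)u=uM$ gives, in the $y$ variable,
\begin{equation}\label{eq:eqn}
\cA^y(h^\beta(z-E)^j)=(\bH^j\bA)_\beta,\qquad\pi(\bH+E)\bA=0,
\end{equation}
and the same holds for $\cA^x$ in the $x$ variable. We draw two consequences.

First, $|\xi|/\rho\lesssim\la\Theta\ra^{1/2}$ and $\la\Theta(\xi+m)\ra\lesssim\la m\ra^2\la\Theta(\xi)\ra$. Hence
$$(\bH+E-E_i)/\rho=\Theta+2\xi\cdot\bn/\rho+T_i,\qquad\|\la\Theta\ra^nT_if\|\lesssim\epsilon\|\la\Theta\ra^{n+1/2}f\|$$
for $0\le n\le r/2$. Multiply \eqref{eq:eqn} by a power of $\bH$ and expand. For $\deg\pi\le n\le r/2$ we get $\|\Theta^n\bA\|\lesssim\|\la\Theta\ra^{n-1/2}\bA\|$, so that $\|\la\Theta\ra^n\bA\|\lesssim1$. It follows that $(\Theta+2\xi\cdot\bn/\rho)^{\deg\pi}\bA=O(\epsilon)$, also with any weight $\la\Theta\ra^C$. Since $(\xi\cdot\bn)^{n_1}=0$, the binomial formula shows that $\Theta^{\deg\pi+n_1}$ is a polynomial multiple of this matrix. So $\Theta^{\deg\pi+n_1}\bA=O(\epsilon)$, and H\"older's inequality gives $\|\Theta\la\Theta\ra^{\deg\pi}\bA\|\lesssim\epsilon^a$. Therefore
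\begin{equation}\label{eq:transport}
\rho^{-j}\bH^j\bA=(2\hat\xi\cdot\bn)^j\bA+O(\epsilon^a),\qquad j<\deg\pi .
\end{equation}

Second, let $\cR$ be the set of frequencies with $||\xi+h|^2-E|\le2b+4$ for one of the $2^d$ points $h=(\pm\kappa_i')$, and let $w=1+\dist(\cdot,\cR)$. For $j\le r$, multiplication by $V$ has norm at most $b$ with respect to the Fourier weight $w^j$. Dividing by the symbol off $\cR$, we obtain for these $h$
$$\|w^jf\|\lesssim\|f\|+\|w^j(|\xi+h|^2+V-E_i)f\| .$$
A unitary matrix triangularizes all the $\bh_i$ at once. The off-diagonal entries of $\bH$ are then multipliers of size $O(\rho w)$. Back substitution, in each factor of $\pi$ in turn, gives $\|w^{r-C}\bA\|\lesssim\rho^C$. Thus, for $r\ge r_0$,
\begin{equation}\label{eq:support}
\|1_{\{w>\rho^{\epsilon_0}\}}\bA\|\lesssim\rho^{-1}\quad\text{in each of the two variables.}
\end{equation}

\medskip
\textbf{Step 4.} We replace $R$ by a Fourier multiplier, at the cost of an error of controlled rank. Let $\zeta=D+k_1$ on $L^2(\T)$, and from now on let $\Theta=\Theta(\zeta)$. Let $\Pi_0$ be the projection onto $|\Theta|\le1/(C_0\ell)$, where $C_0$ is a large constant to be fixed in Step 5. With $\alpha=2\rho/(C_0\ell)$ put
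$$R^\flat=(H(k)+\alpha\Pi_0-z)^{-1},\qquad g=(|D+k|^2+\alpha\Pi_0-z)^{-1}.$$
On a polydisc $|h_i|\le c_0/\ell$, $|z-E|\le c_0\rho/\ell$, both are holomorphic, and
$$|g|\lesssim\rho^{-1}(|\Theta|+1/\ell)^{-1},\qquad\|R^\flat-g\|\lesssim(\ell/\rho)^2 .$$
The Taylor coefficients of $g$ in $(h,z-E)$ therefore satisfy
\begin{equation}\label{eq:g}
|g_{\beta j}|\lesssim\ell^{|\beta|}(\ell/\rho)^{j+1}(1+\ell|\Theta|)^{-1}.
\end{equation}
We have $R-R^\flat=R^\flat(\alpha\Pi_0R-uu^*)$. By the Leibniz rule, replacing $R$ by $R^\flat$ changes $Q$ by an operator of rank at most $C(d)(1+\rank\Pi_0)$.

We may next replace $R^\flat$ by its Hermite interpolation polynomial modulo $(h_i^2-\kappa_i'^2)^8$ and $\pi(z)$. Relative to the radii of the polydisc, the nodes are within $O(\ell\epsilon)$ of the center. By Cauchy's formula, the coefficients of this polynomial differ from the Taylor coefficients by $O(\ell\epsilon)$ times their Cauchy bounds. Using \eqref{eq:eqn} and \eqref{eq:transport}, we find
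\begin{equation}\label{eq:flat}
\cA^x[R^\flat]+\cA^y[R^\flat]=\sum_{\beta\in I,\ j<\deg\pi}g_{\beta j}\circ B_{\beta j}+\mathcal E,
\end{equation}
where
$$B_{\beta j}=\rho^j\big[\big((2\hat\xi_x\cdot\bn)^j+(2\hat\xi_y\cdot\bn)^j\big)\bA\big]_\beta .$$
The error $\mathcal E$ is a sum of boundedly many terms $g'\circ A'$, with $A'$ of bounded rank and $\|g'\|\|A'\|\lesssim\rho^{-1}\ell^C\epsilon^a\lesssim\rho^{-1}$. Put $\cN=\max_\beta\ell^{|\beta|}\|A_\beta\|\gtrsim1$. Then
\begin{equation}\label{eq:B}
\|B_{\beta j}\|\lesssim\rho^j\ell^{-|\beta|-j}\cN .
\end{equation}
In the second case, $\cA_-$ has the same $\cN$ by conjugation.

\medskip
\textbf{Step 5.} We compress $Q$ to the shell
$$S=\{\zeta\in k_1+\Lambda^*:1\le\ell\Theta(\zeta)\le2\},$$
whose Fourier projection we call $\Pi$. By (E), $\#S\asymp\rho^{d-1}/\ell$ and $\rank\Pi_0\lesssim\#S/C_0$, with constants independent of $C_0$.

For $\zeta\in S$ write $\omega=\zeta/|\zeta|$ and $\tau=\ell\Theta(\zeta)$. The sum $\sum g_{\beta j}(\zeta)B_{\beta j}$ is obtained by substituting $h=\bn$ and $z-E=2\rho\hat\xi\cdot\bn$ in $g$. A finite geometric series gives
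$$\sum g_{\beta j}(\zeta)B_{\beta j}=\frac\ell\rho\,F(\omega,\tau)+O(\rho^{-1})\quad\text{in }L^2(\T\times\T),$$
where
$$F=\sum_n\frac{\ell^n}{\tau^{n+1}}\big[p_n(\hat\xi_x-\omega)+p_n(\hat\xi_y-\omega)\big],\qquad p_n(v)=2^n\sum_{|\beta|=n}\frac{n!}{\beta!}v^\beta A_\beta .$$
The functions $\tau^{-n-1}$ are linearly independent on $[1,2]$. Applying Lemma~\ref{lem:sphere} to each Fourier coefficient in $(x,y)$, we get $\iint\|F\|^2d\omega\,d\tau\gtrsim\cN^2$. So $\|F(\omega_0,\tau_0)\|\gtrsim\cN$ at some point.

This kernel has bounded rank. By \eqref{eq:support}, there are unit vectors $v,v'\in L^2(\T)$ such that
$$\phi(\omega,\tau)=\iint v'(x)F(\omega,\tau)(x,y)v(y)\,dx\,dy$$
satisfies $|\phi(\omega_0,\tau_0)|\gtrsim\cN$, and whose spectra are covered by $O(\rho^{d\epsilon_0})$ sets of the kind in (D). By (D), their $L^{2(d+1)/(d-1)}$ norms are $O(\rho^{(d+1)\epsilon_0})$. If $\epsilon_0$ is small, setting them to zero where they exceed $\ell^{1/100}$ changes them by $o(1)$ in $L^2$. We may thus assume $|v|,|v'|\le\ell^{1/100}$. Now $\phi$ is a polynomial in $\omega$ and $1/\tau$ with coefficients $O(\cN)$. By (E),
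\begin{equation}\label{eq:large}
|\phi|\ge c_1\cN\quad\text{at $c_1\#S$ or more points of }S,
\end{equation}
where $c_1>0$ is independent of $C_0$.

It remains to compare $\Pi v'Qv\Pi$ with the multiplier $(\ell/\rho)\phi\Pi$. Split each kernel into its singular value terms $a\otimes a'$, and put $f=v'a$, $f'=a'v$. Since $\|f'\Pi\|_{HS}=\|f'\|_2(\#S)^{1/2}$, any operator $g'$ satisfies
$$\|\Pi fg'f'\Pi\|_{\rm tr}\le\ell^{1/50}\|g'\|\|a\|_2\|a'\|_2\,\#S .$$
Hence $\mathcal E$ contributes $o(\ell\cN\#S/\rho)$ in trace norm.

For the main terms we use the following bound, valid for every $m\in\R^d$ with $|m|\ge\ell^{-1/4}$:
\begin{equation}\label{eq:overlap}
\sum_{\zeta\in S}(1+\ell|\Theta(\zeta+m)|)^{-2}\lesssim\ell^{-1/8}\#S .
\end{equation}
Indeed, $\zeta\in S$ and $|\Theta(\zeta+m)|\le\ell^{-1/2}$ imply $|2\zeta\cdot m+|m|^2|\lesssim\rho\ell^{-1/2}$. This confines $\omega\cdot m/|m|$ to an interval of length $O(\ell^{-1/4})$. Such a band has measure $O(\ell^{-1/8})$, and we apply (E) to a covering of it by caps of radius $1/\ell$. The other terms of the sum are at most $1/\ell$.

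Write $f'=\int f'+f'_0$. Then
$$\|g_{\beta j}f_0'\Pi\|_{HS}^2=\sum_{m\ne0}|\widehat{f'}(m)|^2\sum_{\zeta\in S}|g_{\beta j}(\zeta+m)|^2,$$
and there is a similar formula for $f$. By \eqref{eq:g}, \eqref{eq:B} and \eqref{eq:overlap}, replacing $f$ and $f'$ by their means costs $O(\ell^{1/50-1/16}\ell\cN\#S/\rho)$ in trace norm. What remains is the multiplier $(\ell/\rho)\phi+O(\rho^{-1})$ on $S$.

In the second case of Step 3 we must also treat the terms coming from $\cA_-$. There the shifts in \eqref{eq:overlap} are $m-2\kappa$. They have length at least $2|\kappa|\ge\ell^{-1/4}$ for all $m\in\Lambda^*$, including $m=0$. So these terms as a whole obey the same error bound.

We have shown that
$$\Pi v'Qv\Pi=\frac\ell\rho\,\phi\Pi+Q_1+Q_2,\qquad\rank Q_1\lesssim1+\frac{\#S}{C_0},\quad\|Q_2\|_{\rm tr}=o\Big(\frac{\ell\cN}\rho\#S\Big).$$
Fix $C_0$ large, and then let $\rho$ be large. By \eqref{eq:large} and Weyl's inequalities, the left side has at least $c_1\#S/2\ge p$ singular values above $c_1\ell\cN/(2\rho)$. This gives \eqref{eq:goal}.

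For the original $c$ we obtain $s_p(Q)\gtrsim L^{-C}$ on $L^2$. The norm $\|Q\la D\ra\|$ is moderate, by Cauchy's formula in $(k,z)$, since $u$ is moderate in $C^1$ and $R\la D\ra$ is moderate. So the lower bound survives the restriction to frequencies below a suitable moderate cutoff. There the norms of $L^2$ and $\cH$ differ by a moderate factor. Lemma~\ref{lem:hess} is proved. $\Box$

\section{Analysis of the typical band structure}

In this section $V$ is given by \eqref{eq:V}, and events concerning $V$ are intersected with $\{\|V\|_r\le b\}$. This suffices because $b$ is arbitrary. We first bound the size of clusters, using the argument of Combes, Germinet and Klein \cite{CGK} for Minami's estimate.

\begin{lemma}\label{lem:minami}
The probability that, for some $k$, an interval of length $\delta$ below $\lambda$ contains $N_0$ eigenvalues of $H(k)$ is $O(\lambda^C\delta)$.
\end{lemma}

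\begin{proof}
We may assume $\delta=\Omega^{1-d-2r}$, where $\Omega$ is an even integer much larger than $\lambda$. Fix $k$ and $E\le\lambda$. Fix a basis of $\Lambda^*$ and let $\mathcal Q$ be the set of $m$ whose coordinates are at most $\Omega$ in modulus. Let $y_i$ be the $n=\#\mathcal Q$ points of $(2\Omega+1)^{-1}\Lambda/\Lambda$. Put
$$W=\eta\sum_it_i\sum_{m\in\mathcal Q}e_m(x-y_i),\qquad\eta=\Omega^{-r-3d},$$
with independent real standard Gaussians $t_i$. The covariance of $W$ is $\eta^2n$ on the modes in $\mathcal Q$, which is below that of $G$. So we can write $V=V'+W$ with $V'$ independent of the $t_i$. Except with probability $O(e^{-\Omega})$ all $|t_i|\le\Omega$. Then $\|V'\|_r\le b+1$ and $\|W\|_\infty\lesssim\Omega^{1-d-r}$.

Condition on $V'$. Let $H'=H(k)-W$, let $P'$ be its spectral projection for $[E-1,E+1]$, and let $\Pi$ project on the modes with coordinates at most $\Omega/2$. Elliptic regularity gives $\|(1-\Pi)P'\|\lesssim(\lambda/\Omega)^r$. Each Dirichlet kernel in $W$ has rank one after compression by $\Pi$. Hence
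$$P'WP'=\eta\sum t_iv_iv_i^*+O(\lambda^r\delta),\qquad\sum v_iv_i^*=nP'\Pi P'\ge P',$$
with vectors $v_i$ that depend only on $V'$.

Suppose $H(k)$ has $N_0$ eigenvalues within $2\delta$ of $E$. On their span $1-P'=O(\|W\|_\infty+\delta)$, and $\|W\|_\infty^2\lesssim\delta$. So the matrix $A=P'H'P'+\eta\sum t_iv_iv_i^*$ has $N_0$ eigenvalues in a fixed interval $I$ of length $O(\lambda^r\delta)$.

Let $\pi_j$ be the probability that $A$ has at least $j$ eigenvalues in $I$. Their number is at most $\sum_i\la v_i,1_I(A)v_i\ra$. Replacing $t_i$ by an independent copy changes the number by at most one. Rank one spectral averaging gives $\int\la v_i,1_I(A)v_i\ra dt_i\le|I|/\eta$. Thus $\pi_j\le(n|I|/\eta)\pi_{j-1}$, and for $r\ge6d+2$,
$$\pi_{N_0}\lesssim(\lambda^r\Omega^{3d+1-r})^{N_0}\le\lambda^C\delta^{N_0/6}=\lambda^C\delta^{d+2}.$$
Finally sum over a net of $O(\lambda^C\delta^{-d-1})$ points $(k,E)$.
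\end{proof}

The next lemma follows a familiar scheme from the Malliavin calculus: first show that the differential is rarely degenerate, then change variables. Bounds on derivatives refer to the norm of $L^\infty$, and singular values to that of $\cH$.

\begin{lemma}\label{lem:ball}
Let $Z'\subset\R^n$ be semialgebraic of codimension at least $\varkappa$. There is $p=p(n,d)$ such that the following holds for large $Y$. Let $F:\{\|W\|_\infty\le1/Y\}\to\R^n$ be bounded by $Y$ together with three derivatives, and let $s_p(c\cdot F''(0))\ge1/Y$ for every unit $c$. Then, with $\eta=Y^{-5}$ and $0<\delta<1$,
$$\PP\big(\|G\|_\infty\le Y,\ \dist(F(\eta G),Z')\le\delta\big)\lesssim Y^C\delta^{\varkappa-1/2}.$$
\end{lemma}

\begin{proof}
All events here include $\|G\|_\infty\le Y$. Let $f:\{\|W\|_\infty\le2Y\}\to\R^j$ have first and second derivatives $O(1)$. We claim that for Borel sets $A$ and $0<\tau<1$,
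\begin{equation}\label{eq:basic}
\PP\big(f(G)\in A,\ s_j(f'(G))\ge\tau\big)\lesssim\tau^{-C_j}|A|,\qquad C_j=C_j(d).
\end{equation}
On frequencies above $C/\tau$ the derivative has norm at most $\tau/2$. So, by the Cauchy--Binet formula, some $j\times j$ minor of $f'(G)$ in the remaining $O(\tau^{-d})$ Gaussian coordinates is $\gtrsim\tau^{C}$. Fix this minor and condition on the other coordinates. Divide $\R^j$ into cubes of side $c\tau^C$. On each cube that meets the event, $f$ is injective with Jacobian $\gtrsim\tau^C$. Change variables, and sum over the cubes with their Gaussian weights and over the minors. This proves \eqref{eq:basic}.

Now let $f(W)=F(\eta W)$. For a unit $c$, let $w_1,\dots,w_p$ be orthonormal eigenvectors of $c\cdot F''(0)$ with eigenvalues at least $1/Y$ in modulus. Since $F''(\eta G)-F''(0)=O(Y^{-3})$, the derivative of $W\mapsto(c\cdot f'(W)w_i)_i$ at $G$ has $s_p\ge\eta^2/(2Y)$. By \eqref{eq:basic}, $\PP(\|c\cdot f'(G)\|\le\tau)\lesssim Y^C\tau^p$. A $\tau$-net in $c$ gives
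$$\PP(s_n(f'(G))\le\tau)\lesssim Y^C\tau^{p-n}.$$
By \eqref{eq:basic} and (C), the probability in the lemma is $\lesssim Y^C(\tau^{p-n}+\tau^{-C_n}\delta^\varkappa)$. We may assume $\varkappa\le n$. Take $\tau=\delta^{1/(2C_n)}$ and $p\ge n+2nC_n$.
\end{proof}

\begin{lemma}\label{lem:typical}
There is $a=a(d,r)$ such that the following holds almost surely, with some $c_V>0$. For all $k$ and $\lambda\ge2$, each eigenvalue $E\le\lambda$ of $H(k)$ belongs to a $(2\lambda,c_V\lambda^{-a})$-cluster at $k$ with
$$\dist(M,Z)\ge c_V\lambda^{-a}.$$
\end{lemma}

\begin{proof}
Fix $\lambda,\gamma$ and a point $k_0$ as in Lemma~\ref{lem:hess}. Take $p$ from Lemma~\ref{lem:ball}. Let $Y_0$ be the maximum of $Y(\lambda+1,\gamma/2)$, formed with $b+1$ in place of $b$, and a sufficiently large moderate quantity. For $Y\ge Y_0$ and $\eta=Y^{-5}$ write, in law,
$$V=V'+\eta G,\qquad V'=V_0+\sqrt{1-\eta^2}\,G',$$
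with an independent copy $G'$. Except with probability $O(e^{-Y})$ we have $\|G\|_r\le Y$. Every $(\lambda,\gamma)$-cluster of $V$ then comes from one of the $O(\lambda^d)$ $(\lambda+1,\gamma/2)$-clusters of $V'$. Condition on $V'$ and apply Lemma~\ref{lem:ball} to the jet of $M_W$, with $Y=Y_0\delta^{-\epsilon_1}$ and a small exponent $\epsilon_1$. By Lemma~\ref{lem:codim}, for $k_0\notin\frac12\Lambda^*$,
$$\PP\big(\text{some $(\lambda,\gamma)$-cluster at $k_0$ has }\dist(M,Z)\le\delta\big)\lesssim Y_0^C\delta^{d+1/4}.$$
For $k_0\in\frac12\Lambda^*$ we get $Y_0^C\delta^{1/4}$ for the distance to $Z\cap J^s$. Since $Z$ is a cone, \L ojasiewicz's inequality turns this into $Y_0^C\delta^{a_0}$ for the distance to $Z$, with some $a_0\in(0,1/4]$.

Jets are Lipschitz in $k$ with a moderate constant. We use a $\delta$-net in $k$, with $(\lambda+1,\gamma/2)$ in place of $(\lambda,\gamma)$, and enlarge $Y_0$ accordingly. Outside an event of probability
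\begin{equation}\label{eq:bad}
O(Y_0^C\delta^{a_0}),
\end{equation}
all $(\lambda,\gamma)$-clusters at all points allowed in Lemma~\ref{lem:hess} then satisfy $\dist(M,Z)>\delta$. If only clusters above a fixed large energy are counted, $Y_0$ is moderate.

Now let $\lambda$ run over the powers of $2$, and apply the Borel--Cantelli lemma three times. By Lemma~\ref{lem:minami}, for large $\lambda$ no interval of length $N_0\lambda^{-a_1}$ below $2\lambda$ contains $N_0$ eigenvalues. So every eigenvalue $E\le\lambda$ lies in a $(2\lambda-1,\lambda^{-a_1})$-cluster. Suppose $E\ge\lambda/2$. By \eqref{eq:bad}, the high $(2\lambda,\lambda^{-a_1}/2)$-clusters at points of $\frac12\Lambda^*$ have $\dist(M,Z)\ge\lambda^{-a_2}$. By the Lipschitz bound, our cluster obeys a bound of the same kind when $k$ is within $\lambda^{-a_3}$ of $\frac12\Lambda^*$, for a suitable $a_3\geq a_1$. For the other $k$ we use \eqref{eq:bad} with $\gamma=\lambda^{-a_3}$.

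This proves the lemma for all $E$ above a random threshold. Letting $\delta\to0$ in \eqref{eq:bad}, for countably many $\lambda$ and $\gamma$, shows that almost surely no cluster at all has its jet in $Z$. The set of pairs $(k,E)$ below the threshold is compact, so they are covered by decreasing $c_V$.
\end{proof}

\section{Analysis of $K(t,x,x')$}

Put $\beta_d=d/2-\sigma_d$. We first show that the constants in the classical estimates (B) depend polynomially on the distance to the non-tame jets. In this section $0<\delta\le1/2$.

\begin{lemma}\label{lem:scalar}
Let $n\ge d$. Let $\Phi$ be holomorphic and bounded by $1$ on the unit polydisc of $\C^n$, and real on $\R^n$. Suppose its $7$-jet at $0$ is at distance at least $\delta$ from the non-tame jets. There is $C=C(n,d)$ such that, for $\varphi$ supported in $|y|\le\delta^C$,
$$\Big|\int e^{it\Phi}\varphi\,dy\Big|\le\delta^{-C}(1+|t|)^{\beta_d-n/2}\|\varphi\|_{C^C}.$$
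\end{lemma}

\begin{proof}
Let $p$ be the Taylor polynomial, so that $|\Phi-p|\le C_1|y|^8$ for $|y|\le1/2$. By a normalization of $p$ we mean a model $\Phi_0$ from (B), a number $\mu\ge1$ and a real polynomial map $\chi$ of degree at most $7$, with $\chi(0)=0$ and $\chi'(0)$ invertible, such that on the closed unit polydisc
$$|\chi|<1/2,\qquad|\mu(p\circ\chi-p(0))-\Phi_0|+C_1\mu|\chi|^8<\epsilon_* .$$
Every tame $p$ has one. In the noncritical case, and when $d\ge6$, take a linear map and dilate by $\mu^{-1}$ or $\mu^{-1/2}$. Otherwise (A) gives coordinates in which $p=p(0)+\Phi_0+O(|y|^8)$. The model is quasihomogeneous with weights at least $1/7$, so its dilation makes both errors $O(\mu^{-1/7})$.

The infimum of $\mu+\|\chi'(0)^{-1}\|$ over all normalizations is a semialgebraic function of $p$. It is locally bounded on the tame jets, because the inequalities are strict. Its supremum over the compact set of bounded jets at distance at least $\delta$ from the non-tame ones is thus finite and semialgebraic in $\delta$. By (C) it is at most $\delta^{-C}$. The inverse function theorem now lets us substitute $y=\chi(y')$ on the support of $\varphi$, with $|y'|\le\epsilon_*$, and (B) applies with $t/\mu$ in place of $t$.
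\end{proof}

\begin{lemma}\label{lem:matrix}
Let $M(h)$ be holomorphic and bounded by $1/\delta$ for $|h|\le\delta$, and Hermitian of size $N\le N_0$ for real $h$. Suppose $\dist(M,Z)\ge\delta$. For $\varphi$ supported in $|h|\le\delta^C$,
$$\sup_{x\in\R^d}\Big\|\int e^{ix\cdot h}e^{itM(h)}\varphi(h)\,dh\Big\|\le\delta^{-C}(1+|t|)^{-\sigma_d}\|\varphi\|_{C^C}.$$
\end{lemma}

\begin{proof}
After rescaling $h$ and $t$, and replacing $\delta$ by a power, we may assume that $M$ is bounded by $1$ on the unit polydisc. We may also assume $|t|\ge1$.

By Cauchy's formula, $e^{itM}$ is the divided difference of $s\mapsto e^{its}\adj(s-M)$ at the eigenvalues of $M$. If $\omega$ is uniform on the unit sphere of $\C^N$, then $(|\omega_i|^2)$ is uniform on the simplex. So the classical Hermite--Genocchi formula for divided differences reads
\begin{equation}\label{eq:HG}
e^{itM}=\frac1{(N-1)!}\int_{\C P^{N-1}}\partial_s^{N-1}\big[e^{its}\adj(s-M)\big]_{s=\la\omega,M\omega\ra}\,d\omega .
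\end{equation}
Our integral becomes a sum of terms $t^j$, $j\le N-1$, times oscillatory integrals in $d+2N-2$ variables. They have smooth amplitudes and the phase \eqref{eq:phase}, with $M$ in place of $B$ and $v=-x/t$.

For bounded $v$, \L ojasiewicz's inequality shows that the jets of these phases are at distance at least $\delta^C$ from the non-tame jets, uniformly in $U$. For large $v$ the same is true of $\Phi/|v|$, whose gradient is bounded below, and we use $t|v|$ as the parameter. Take a partition of unity on $\C P^{N-1}$ at scale $\delta^{C}$ and apply Lemma~\ref{lem:scalar}, after a fixed rescaling. The resulting power of $|t|$ is
$$(N-1)+\beta_d-\tfrac12(d+2N-2)=-\sigma_d .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $V$ satisfy Lemma~\ref{lem:typical}. Decompose $(1+E^2)^{-\nu}$ dyadically into pieces $f_\lambda$, supported in $|E|\le\lambda$, whose derivatives are $O(\lambda^{-2\nu})$. In \eqref{eq:K} insert partitions of unity in $k$ and in $E$ at scale $c\lambda^{-a'}$, where $a'$ is large in terms of $d,r$ and $c$ is small in terms of $V$. There are $O(\lambda^C)$ terms $\chi(k)f(E)$.

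A term vanishes unless its support contains a point $(k_0,E_0)$ with $E_0$ an eigenvalue of $H(k_0)$. Take the cluster given by Lemma~\ref{lem:typical} at this point. On the support of $\chi$, the eigenvalues outside the cluster avoid the support of $f$. The term is therefore
$$\int\chi(k)e^{ik\cdot(x-x')}\,u(k,x)\,e^{itM(k)}f(M(k))\,u(k,x')^*\,dk .$$
The $k$-derivatives of the amplitudes, up to the order required, are $O(\lambda^{C-2\nu})$ uniformly in $x,x'$. By Lemma~\ref{lem:matrix},
$$\|e^{itH}f_\lambda(H)\|_{L^1\to L^\infty}\le C_V\lambda^{C-2\nu}(1+|t|)^{-\sigma_d},$$
where the exponent $C$ does not depend on $\nu$. For $2\nu>C$ we can sum over $\lambda$.
\end{proof}

\section{Optimality of the decay exponents}

We prove Theorem~\ref{thm:opt}. Note that $q=1$ for $d=2$ and $q=2$ for $d=3,4,5$. Say that a function on $\R^d$ has property $(*)$ at a point if its Hessian there has a kernel of dimension $q$ and, when $d=2,4,5$, its cubic Taylor term on this kernel is respectively $0$, $y_1^2y_2$, $y_1^3$ in suitable linear coordinates. Near such a jet, $(*)$ is given by smooth equations: the vanishing of a Schur complement, and respectively $1,1,2$ equations on the cubic.

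Give the kernel variables the weights
$$\tfrac14\ \ (d=2),\qquad(\tfrac38,\tfrac14)\ \ (d=4),\qquad(\tfrac13,\tfrac14)\ \ (d=5),\qquad(\tfrac13,\dots,\tfrac13)\ \ \text{otherwise},$$
and the other variables the weight $\frac12$. These weights $w_i$ add up to $\sigma_d^*$. Under $(*)$, every Taylor monomial of degree at least two has weight at least one.

\medskip
\textbf{Step 1.} Suppose a simple band $E(k)$ has property $(*)$ at $k_0$. Take $\chi\ge0$ smooth, with small support and $\chi(0)=1$. In the coordinates above, put $\chi_t(k)=\chi\big((t^{w_i}(k-k_0)_i)_i\big)$ and
$$\psi_0(x)=\int\chi_t(k)(1+E(k)^2)^\nu e^{ik\cdot x}u(k,x)\,dk .$$
Rescaling and integration by parts give $\|\psi_0\|_1\lesssim1$ for $t>1$. On the other hand,
$$e^{itH}(1+H^2)^{-\nu}\psi_0(x)=\int\chi_t(k)e^{i(k\cdot x+tE(k))}u(k,x)\,dk .$$
By periodicity there is $x=-t\nabla E(k_0)+O(1)$ with $|u(k_0,x)|\ge1$. At this $x$, the phase and $u$ vary by less than $1/10$ on the support of $\chi_t$. The integral is thus $\gtrsim t^{-\sigma_d^*}$ in modulus. It remains to find a band on which $(*)$ holds in a stable way.

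\medskip
\textbf{Step 2.} We first do this for the model
$$f(y)=|y|^2+\sum_{j=1}^d\frac{c_j}{s_j},\qquad s_j=n_j\cdot y,\quad c_j\neq0 .$$
Its second and third derivatives are $2I+\sum a_jn_j^{\otimes2}$ and $\sum b_jn_j^{\otimes3}$, where $a_j=2c_js_j^{-3}$ and $b_j=-6c_js_j^{-4}$. All nonzero values of $a_j,b_j$ are attained. When $s_j$ varies, $db_j=(4b_j/3a_j)\,da_j$. For the moment we treat the $s_j$ as independent variables and take all $n_j\in\R^q$. We look for a solution of the equations for $(*)$ at which their differential in $s$ is onto.

For $d=3$ or $d\ge6$, choose generic $n_j$, so that the $n_j^{\otimes2}$ span the symmetric $q\times q$ matrices, and nonzero $a_j$ with $\sum a_jn_j^{\otimes2}=-2I_q$. For $d=2$, take $n_1=n_2=1$, $a_1=a_2=-1$, $b_1=-b_2=1$. In both cases the differential is onto.

For $d=4,5$, take $n_j=(j,1)$. By Lagrange interpolation the nonzero numbers
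$$b_j=\frac{j-10}{\prod_{i\ne j}(j-i)}$$
make $\sum b_j(jy_1+y_2)^3$ equal to $3y_1^2y_2$ if $d=4$, and to $y_1^3$ if $d=5$. Take $a_j$ small and nonzero for $j>3$, and solve $\sum a_jn_j^{\otimes2}=-2I_2$ for $a_1,a_2,a_3$. They are close to $-7,8,-3$. Use $(a_j)_{j\le3}$ and $(b_j)_{j>3}$ as variables. As the small $a_j$ tend to zero, the differential tends to a block triangular matrix. The first diagonal block is invertible because $n_1^{\otimes2},n_2^{\otimes2},n_3^{\otimes2}$ are a basis. The tangent space to the set of admissible cubics consists of the multiples of $y_1$ if $d=4$, and of $y_1^2$ if $d=5$. Modulo this space the cubes $(jy_1+y_2)^3$, $j>3$, are a basis. So the second block is invertible too.

By the implicit function theorem we may now perturb the $n_j$ so that they are independent and parallel to vectors $m_j\in\Lambda^*$. Then $f$ has property $(*)$ at a point $y_0$, and every $C^4$-small perturbation of $f$ has it nearby. When $c_j$ varies instead of $s_j$, we have $db_j=(b_j/a_j)da_j$. For $n_j\in\R^q$ this only rescales the rows belonging to the cubic, so the differential in $c$ is also onto, and remains so after the perturbation. By changing $c$ we can therefore move $y_0$ off any finite set of hyperplanes.

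\medskip
\textbf{Step 3.} Choose the signs of the $m_j$ and numbers $\alpha_j>0$ so that $c_j/(n_j\cdot y)=-\alpha_j^2/(2m_j\cdot y)$. Let $\xi_0$ solve $|\xi_0+m_j|=|\xi_0|$ for $1\le j\le d$. By Step 2 we may assume that $m\cdot y_0\ne0$ for the finitely many $m\ne0$ with $|\xi_0+m|=|\xi_0|$. The vectors $-m_j$ are not among these. Put
$$V=\varepsilon\sum_j\alpha_j(e_{m_j}+e_{-m_j}),\qquad k=\xi_0+\varepsilon^{2/3}y .$$
For complex $y$ near $y_0$, the free eigenvalue $k\cdot k$ is separated from the others by $\gtrsim\varepsilon^{2/3}$. Second order perturbation theory gives a simple eigenvalue
$$E(k)=|\xi_0|^2+2\varepsilon^{2/3}\xi_0\cdot y+\varepsilon^{4/3}\big(f(y)+O(\varepsilon^{1/3})\big).$$
By Cauchy's estimates the error is also small in $C^4$. For a fixed small $\varepsilon$, this band has property $(*)$ at some point, and the same holds for all uniformly close potentials. Since the law of $V_0+G$ has full support in $X_r$, Theorem~\ref{thm:opt} follows. $\Box$

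\medskip
We end with two consequences of the upper bound and its proof.

\begin{cor}\label{cor}
\begin{enumerate}
\item For almost every potential \eqref{eq:V} and all $p_1,p_2\in[2,\infty]$ with $1/p_1+\sigma_d/p_2\le\sigma_d/2$,
$$\|e^{itH}\psi_0\|_{L^{p_1}(\R;L^{p_2}(\R^d))}\le C\|(1+H^2)^{\nu/2}\psi_0\|_{L^2}.$$
\item For each $\lambda$ there is an open dense set of real $V\in C^\infty(\T)$ such that $\|e^{itH}f(H)\|_{L^1\to L^\infty}\le C_{V,f}(1+|t|)^{-\sigma_d}$ for all $f\in C_c^\infty(-\infty,\lambda)$.
\end{enumerate}
\end{cor}

\begin{proof}
Part 1 follows from \eqref{eq:main} and the theorem of Keel and Tao \cite{KT}, since $\sigma_d\ne1$. For part 2, consider the potentials for which every eigenvalue $E\le\lambda$ of every $H(k)$ lies in a cluster whose jet is not in $Z$. By compactness this condition is open in the uniform topology, and Section 5 gives the estimate. By Lemma~\ref{lem:typical} the condition is dense in $X_r$ for every large $r$. Since it is open, it is also dense in $C^\infty$.
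\end{proof}

\section{Appendix}

\noindent\textbf{(A) Singularities} (\cite{AGV}, vol.~I, Part II). A critical germ with Milnor number $\mu$ is determined, up to a change of coordinates, by its $(\mu+1)$-jet. If $\mu\le6$, it is equivalent, up to a constant and a sum of terms $\pm y_i^2$ in the remaining variables, to one of
$$A_\mu:\ \pm y_1^{\mu+1},\qquad D_\mu:\ y_1^2y_2\pm y_2^{\mu-1},\qquad E_6:\ y_1^3\pm y_2^4 .$$
Among critical $7$-jets in any number of variables, those with $\mu\ge d+2$ form an algebraic set of codimension at least $d+1$ when $d\le5$. Those of corank greater than $q$ form an algebraic set of codimension at least $(q+1)(q+2)/2\ge d+1$.

\medskip
\noindent\textbf{(B) Stable estimates.} In $n\ge d$ variables we use finitely many models $\Phi_0$. One is $y_1$. If $d\le5$, the others are the forms in (A) with $\mu\le d+1$. If $d\ge6$, they are the sums of at least $n-q$ terms $\pm y_i^2$. There are $\epsilon_*,C>0$ such that
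$$\Big|\int e^{it\Phi}\varphi\,dy\Big|\le C(1+|t|)^{\beta_d-n/2}\|\varphi\|_{C^C}$$
whenever $\Phi$ is real on $\R^n$ and holomorphic with $|\Phi-\Phi_0|\le\epsilon_*$ on the unit polydisc, and $\varphi$ is supported in $|y|\le\epsilon_*$. For linear and quadratic models this is integration by parts or stationary phase. For the others it is due to Duistermaat \cite{Du} and, in this form, Karpushkin \cite{Ka}; see \cite[\S2.2]{BCH} for the addition of squares. The loss from $n/2$ is $\frac12-\frac1{\mu+1}$ for $A_\mu$, $\frac12-\frac1{2\mu-2}$ for $D_\mu$, and $\frac5{12}$ for $E_6$. Its maximum over $\mu\le d+1$ is $\beta_d=\frac14,\frac13,\frac38,\frac5{12}$ for $d=2,3,4,5$.

\medskip
\noindent\textbf{(C) Semialgebraic sets} (\cite{BCR}, \cite{Wo}). A finite semialgebraic function of $\delta>0$ is $O(\delta^{-C})$ as $\delta\to0$. If $f,g$ are continuous and semialgebraic on a compact semialgebraic set, and $f=0$ implies $g=0$, then $|g|^C\lesssim|f|$ (\L ojasiewicz). The $\delta$-neighborhood of a fixed semialgebraic subset of $\R^n$ of codimension $\varkappa$ meets a ball of radius $Y\ge1$ in volume $O(Y^n\delta^\varkappa)$ for $\delta<1$.

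\medskip
\noindent\textbf{(D) Decoupling.} If $\hat f$ is supported in $\{m\in\Lambda^*:||m+k|^2-\rho^2|\le b'\}$, then for every $\epsilon>0$, uniformly in $k\in\R^d$ and $\rho\ge1$,
$$\|f\|_{L^{2(d+1)/(d-1)}(\T)}\le C_{\epsilon,b',\Lambda}\,\rho^\epsilon\|f\|_{L^2(\T)} .$$
This is the $\ell^2$ decoupling theorem of Bourgain and Demeter \cite{BD} for the $O(\rho^{-2})$-neighborhood of the unit sphere. After dilation by $\rho$, each cap contains $O(1)$ lattice points.

\medskip
\noindent\textbf{(E) Lattice points in shells.} Let $1\le\ell\le\rho^\theta$, with $\theta$ small in terms of $d$ and $\rho$ large. Consider the set of $\zeta$ with direction in a cap of radius at least $\ell^{-1}$, and with $|\zeta|$ in a subinterval of $[\rho-1,\rho+1]$ of length at least $\ell^{-2}$. The number of points of $k+\Lambda^*$ in this set is comparable to its volume, uniformly in $k$. To see this, take a smooth majorant and minorant of the form $\chi_1(\zeta/|\zeta|)\chi_2(|\zeta|)$, where the $j$-th derivatives of $\chi_1,\chi_2$ are $O(\ell^{2j})$. Integration by parts, followed by van der Corput's lemma on spheres, bounds their Fourier transforms at $l\in\Lambda\setminus\{0\}$ by $O(\ell^C\rho^{d-3/2}|l|^{-d-1})$. The volume is $\gtrsim\rho^{d-1}\ell^{-d-1}$, so Poisson summation gives the claim.

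\begin{thebibliography}{BDFY}
\bibitem[AGV]{AGV} V.~I. Arnold, S.~M. Gusein-Zade, A.~N. Varchenko, \emph{Singularities of Differentiable Maps}, I, II, Birkh\"auser, 1985, 1988.
\bibitem[BCH]{BCH} C. Bi, J. Cheng, B. Hua, \emph{The wave equation on lattices and oscillatory integrals}, arXiv:2312.04130.
\bibitem[BDFY]{BDFY} A. Black, D. Damanik, J. Fillman, G. Young, \emph{Dispersive estimates for limit-periodic Schr\"odinger operators}, arXiv:2611.31497.
\bibitem[BCR]{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
\bibitem[BG]{BG} V. Borovyk, M. Goldberg, \emph{The Klein--Gordon equation on $\mathbb Z^2$ and the quantum harmonic lattice}, J. Math. Pures Appl. 107 (2017).
\bibitem[BD]{BD} J. Bourgain, C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).
\bibitem[Ca]{Ca} K. Cai, \emph{Dispersion for Schr\"odinger operators with one-gap periodic potentials on $\R^1$}, arXiv preprint, 2004.
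\bibitem[CV]{CV} Y. Colin de Verdi\`ere, \emph{Sur les singularit\'es de van Hove g\'en\'eriques}, M\'em. Soc. Math. France 46 (1991).
\bibitem[CGK]{CGK} J.-M. Combes, F. Germinet, A. Klein, \emph{Generalized eigenvalue-counting estimates for the Anderson model}, J. Stat. Phys. 135 (2009).
\bibitem[Cu]{Cu} S. Cuccagna, \emph{Dispersion for Schr\"odinger equation with periodic potential in 1D}, Comm. Partial Differential Equations 33 (2008).
\bibitem[DFY]{DFY} D. Damanik, J. Fillman, G. Young, \emph{Optimal dispersion for discrete periodic Schr\"odinger operators}, arXiv:2505.14475.
\bibitem[Du]{Du} J.~J. Duistermaat, \emph{Oscillatory integrals, Lagrange immersions and unfolding of singularities}, Comm. Pure Appl. Math. 27 (1974).
\bibitem[Fi]{Fi} N.~E. Firsova, \emph{On the time decay of a wave packet in a one-dimensional finite band periodic lattice}, J. Math. Phys. 37 (1996).
\bibitem[JSS]{JSS} J.-L. Journ\'e, A. Soffer, C.~D. Sogge, \emph{Decay estimates for Schr\"odinger operators}, Comm. Pure Appl. Math. 44 (1991).
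\bibitem[Ka]{Ka} V.~N. Karpushkin, \emph{A theorem concerning uniform estimates of oscillatory integrals when the phase is a function of two variables}, Trudy Sem. Petrovsk. 10 (1984); J. Soviet Math. 35 (1986).
\bibitem[KT]{KT} M. Keel, T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).
\bibitem[KR]{KR} F. Klopp, J. Ralston, \emph{Endpoints of the spectrum of periodic operators are generically simple}, Methods Appl. Anal. 7 (2000).
\bibitem[Sc]{Sc} P. Schultz, \emph{The wave equation on the lattice in two and three dimensions}, Comm. Pure Appl. Math. 51 (1998).
\bibitem[TY]{TY} Z. Tao, M. Yang, \emph{Band edges of periodic Schr\"odinger operators are generically isolated and nondegenerate}, arXiv:2608.30189.
\bibitem[Wo]{Wo} R. Wongkew, \emph{Volumes of tubular neighbourhoods of real algebraic varieties}, Pacific J. Math. 159 (1993).
\end{thebibliography}

\end{document}
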